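\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bU}{\mathbf U}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\se}{\mathsf e}
\newcommand{\sh}{\mathsf h}
\newcommand{\sff}{\mathsf f}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
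\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\git}{/\!\!/}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\GSO}{\mathrm{GSO}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\sst}{\mathrm{ss}}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Strongly tempered spherical pairs]{Multiplicity one for strongly tempered spherical pairs over $\R$ and $\C$}
\author{Claude}
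\date{Autonomous unpublished manuscript}

\subjclass[2020]{22E45, 22E46 (Primary)}
\keywords{Spherical pairs, Casselman-Wallach representations, generalized Whittaker models, Carleman estimates, modules of covariants}

\begin{abstract}
Let $G$ be a real or complex reductive group. Let $(HU,\psi)$ be obtained by Whittaker induction from a strongly tempered spherical pair with trivial generic Borel stabilizer and with all simple roots of type T. We prove that an irreducible Casselman-Wallach representation of $G$ has at most one continuous $(HU,\psi)$-equivariant functional, up to scalars. The proof uses no classification. It recovers the uniqueness of Whittaker, Bessel and Ginzburg-Rallis models, and it establishes Archimedean multiplicity one for all ten models of Wan and Zhang, including those on $\GSp_{10}$, $\GSO_{12}$ and $E_7$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

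Let $\bG$ be a connected reductive group over $\R$. Complex groups are included by restriction of scalars. Fix an even $\mathfrak{sl}_2$-triple $(\se,\sh,\sff)$, possibly zero, in the real Lie algebra of $\bG$. Let $\bL$ be the centralizer of $\sh$, and let $\bU$ be the unipotent subgroup given by the positive eigenspaces of $\sh$. Let $\bH\subset\bL$ be a reductive subgroup over $\R$ which centralizes the triple. We write $G,L,U,H$ for the groups of real points and $\g,\fl,\fu,\h$ for the complexified Lie algebras. The Killing form defines a character of $HU$:
\[
 \psi(h\exp X)=e^{i\la \sff,X\ra},\qquad h\in H,\ \exp X\in U.
\]

When a cocharacter $\gamma$ acts on a vector space $E$, let $|E|_\gamma$ be the sum of the absolute values of its weights, counted with multiplicity. We impose two conditions. Both concern only the complexification of the pair $(\bL,\bH)$.
\begin{itemize}
\item[(H1)] $\bH$ acts simply transitively on a dense open subset of the flag variety of $\bL$. For each simple root $\alpha$ of $\bL$, the connected stabilizer in $\bH$ of a generic minimal parabolic subgroup of type $\alpha$ is a torus.
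\item[(H2)] $|\fl|_\gamma>2|\h|_\gamma$ for every nontrivial cocharacter $\gamma$ of $\bH$.
\end{itemize}
In the language of \cite{SV}, (H1) says that the pair is spherical, with trivial generic stabilizer and with all simple roots of type T. Condition (H2) is strong temperedness, in the numerical form of \cite{BK}.

\begin{introtheorem}\label{A}
Assume (H1) and (H2). For every irreducible Casselman-Wallach representation $V$ of $G$, the space $\Hom_{HU}(V,\psi)$ of continuous equivariant functionals has dimension at most one.
\end{introtheorem}

For a principal triple and $\bH=1$ this is Shalika's theorem \cite{Sh}. For the zero triple and the diagonal subgroups
\[
 \GL_n\subset\GL_{n+1}\times\GL_n,\quad \mathrm U_n\subset \mathrm U_{n+1}\times \mathrm U_n,\quad \mathrm{SO}_n\subset\mathrm{SO}_{n+1}\times\mathrm{SO}_n
\]
it is the theorem of Sun and Zhu \cite[Theorem B]{SZ}, whose general linear case is also due to Aizenbud and Gourevitch \cite{AG}. Whittaker induction of these pairs gives the Bessel models of \cite{JSZ1}. Each of these results was proved by an analysis of invariant distributions tailored to the groups in question. Theorem \ref{A} derives them all from two conditions on a complex pair. The stabilizer condition cannot be dropped, as the diagonal torus of $\mathrm{SL}_2(\R)$ shows.

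Wan and Zhang \cite{WZ1,WZ2} have studied ten further strongly tempered pairs, whose periods are expected to detect central $L$-values. Three of them are reductive:
\begin{equation}\label{red}
\begin{gathered}
 (\GL_4\times\GL_2,\ \GL_2\times\GL_2),\qquad (\GU_4\times\GU_2,\ (\GU_2\times\GU_2)^0),\\
 (\GSp_6\times\GSp_4,\ (\GSp_4\times\GSp_2)^0).
\end{gathered}
\end{equation}
The superscript means that the two similitude factors agree. The other seven are Whittaker inductions of the trilinear $\GL_2$ model, with $\bG$ one of
\begin{equation}\label{whit}
 \GL_6,\ \ \GU_6,\ \ \GSp_{10},\ \ \GSp_6\times\GL_2,\ \ \GSO_8\times\GL_2,\ \ \GSO_{12},\ \ E_7^{\mathrm{ad}}.
\end{equation}

\begin{introtheorem}\label{B}
Let $(G,HU,\psi)$ be one of these ten models, or an inner form of one, over $\R$ or $\C$. Let $\chi$ be a character of $H$ which factors through the real points of the torus $\bH/[\bH,\bH]$. Then $\dim\Hom_{HU}(V,\chi\psi)\le1$ for every irreducible Casselman-Wallach representation $V$ of $G$.
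\end{introtheorem}

The case of $\GL_6$ is the Ginzburg-Rallis model, treated in \cite{JSZ2}, and the case of $\GU_6$ is in \cite{GMZ}. Over $p$-adic fields, Ge has recently proved multiplicity one for the first two pairs in \eqref{red} and for the last five groups in \eqref{whit}, model by model \cite{Ge1,Ge2}. To our knowledge, Theorem \ref{B} is new for the eight models other than $\GL_6$ and $\GU_6$. We do not treat Fourier-Jacobi models, and we do not decide when the multiplicity equals one.

The proof follows the symmetry principle of Gelfand and Kazhdan \cite{GK}, but it involves no descent of distributions. Its first half is analytic. Carleman estimates, in the spirit of Agmon \cite{Ag}, determine the exact rate of decay of generalized Whittaker functions. This turns a continuous functional into a functional on an associated graded module, localized at the Kostant-Sekiguchi partner of $\sff$. A link of this kind was found by Matumoto \cite{Mat} for principal nilpotents.

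The second half is algebraic. It shows that a Chevalley anti-involution acts trivially on the resulting graded space. Here (H2) enters as exactly the inequality needed in Van den Bergh's theorem on Cohen-Macaulay modules of covariants \cite{VdB}. The passage from invariant functionals to moment map equations through leading terms goes back to Howe \cite{Ho}. A Gaussian argument of a similar kind was recently used for complex symmetric pairs in \cite{LXY}.

\section{A graded formulation}

Choose a Cartan involution $\theta$ which preserves $\bH$ and satisfies $\theta\se=-\sff$. Write $\g=\fk\oplus\p$, $\bK=\bG^\theta$ and $K=G^\theta$. A subscript $L$ or $H$ denotes intersection with $\bL$ or $\bH$, or with its Lie algebra. A subscript $\R$ denotes the real form. Extend the Killing form to an invariant form $\la\,,\ra$ on $\g$ such that $|X|^2=-\la X,\theta X\ra$ is positive definite on $\g_\R$, and use it to identify $\g$ with $\g^*$. Let $\CN$ be the nilpotent cone and $r$ the rank of $\g$. By (H1),
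\begin{equation}\label{rank}
 \dim\fl-2\dim\h=r.
\end{equation}

Put
\[
 x_0=\tfrac12(-\sh+i\se+i\sff),\qquad y_0=\overline{x_0},\qquad h_0=i(\se-\sff).
\]
Then $(x_0,h_0,y_0)$ is an $\mathfrak{sl}_2$-triple centralized by $\bH$, with $x_0,y_0\in\p$ and $h_0\in\fk$. We shall use three affine spaces:
\[
 \CA=(x_0+\p_L)\cap\h^\perp,\qquad \Sigma=(x_0+\g^{y_0})\cap\h^\perp,\qquad \Sigma_\p=\Sigma\cap\p.
\]

\begin{lem}\label{compl}
Both $\p^{y_0}$ and $\p_L$ are complements of $[\fk,x_0]$ in $\p$.
\end{lem}
\begin{proof}
It suffices to show that $\g^{y_0}$ and $\fl$ are complements of $[\g,x_0]$ in $\g$. The first claim is standard. For the second, realize an irreducible constituent of $\g$ as the binary forms of degree $2j$ in variables $u,v$. The kernel of $\sh$ is spanned by $(uv)^j$. The image of $x_0$ consists of the multiples of one of the forms $u\pm iv$, so it does not contain $(uv)^j$.
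\end{proof}

Let $V$ be a Casselman-Wallach representation with an infinitesimal character. A \emph{generating subspace} is a finite dimensional $K$-stable subspace $V_0$ which generates the $K$-finite vectors. It defines a filtration $V_k=U_k(\g)V_0$. Then $\gr V$ is a finitely generated graded $\bK$-equivariant $\C[\p]$-module, supported in $\CN$. For a $\C[\p]$-module $\CF$ and a subvariety $Y\subset\p$, let $\CF|_Y$ be the quotient of $\CF$ by the ideal of $Y$.

A \emph{symmetry} $\tau$ is an involution of $\bG$ together with a compatible involution of $V$. We require it to commute with $\theta$, to fix the triple, and to preserve $\bH$, $\la\,,\ra$ and $V_0$. Theorem \ref{A} rests on the next two results.

\begin{thm}\label{an}
Let $V$ and $V_0$ be as above and let $\tau$ be a symmetry. Suppose that some nonzero $\ell\in\Hom_{HU}(V,\psi)$ satisfies $\ell\circ\tau=-\ell$. Then $-1$ is an eigenvalue of $\tau$ on $(\gr V|_{\Sigma_\p})^{K_H}$.
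\end{thm}

\begin{thm}\label{alg}
Let $V$ be irreducible. There exist a sign $\epsilon$ and a generating subspace of the representation $V\widehat\otimes V$ of $G\times G$ with the following property. The subspace is stable under $\tau(u\otimes v)=\epsilon\, v\otimes u$, and $\tau$ is the identity on
\[
 \bigl(\gr(V\widehat\otimes V)|_{\Sigma_\p\times\Sigma_\p}\bigr)^{K_H\times K_H}.
\]
\end{thm}

Theorem \ref{an} is proved in Sections \ref{s4} and \ref{s5}, and Theorem \ref{alg} in Sections \ref{s6} and \ref{s7}.

\section{Adjoint orbits and the slices}

We shall often use the following case of Luna's criterion \cite{Lu3}. Let a reductive group $\mathbf J$ act on an affine variety $X$, and let $\vartheta$ be a compatible pair of involutions of $\mathbf J$ and $X$. Then $X^\vartheta\git\mathbf J^\vartheta\to X\git\mathbf J$ is finite. Moreover, a point of $X^\vartheta$ has a closed $\mathbf J^\vartheta$-orbit if and only if it has a closed $\mathbf J$-orbit.

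\begin{lem}\label{fin}
Let $\CF$ be a finitely generated graded $\bK$-equivariant $\C[\p]$-module supported in $\CN$. Then $(\CF|_{\p_L\cap\h^\perp})^{K_H}$ and $(\CF|_\CA)^{K_H}$ are finite dimensional. In particular, $\CA\cap\CN$ contains only finitely many closed $\bK_H$-orbits.
\end{lem}
\begin{proof}
Since $(\bL,\bH)$ is spherical, $\C[\fl\cap\h^\perp]^\bH$ is finite over $\C[\fl]^\bL$ by \cite{Kn1}. By Luna's criterion for $-\theta$, so is $\C[\p_L\cap\h^\perp]^{K_H}$. This gives the first assertion. The ideal of $\CA$ is generated by affine functions whose linear parts define $\p_L\cap\h^\perp$. So the second assertion follows by taking leading terms. For the last one, take $\CF=\C[\p\cap\CN]$.
\end{proof}

\begin{lem}\label{orb}
For every adjoint orbit $\CO\subset\g$, the set $\CO\cap\Sigma$ is isotropic in $\CO$. For generic $\CO$ it is a single free $\bH$-orbit.
\end{lem}
\begin{proof}
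The triples $(x_0,h_0,y_0)$ and $(\sff,-\sh,\se)$ are conjugate under the centralizer of $\bH$, so we may use the latter. Put $\bR=\bH\bU$ and $\Psi=\sff+\fr^\perp$. The action map identifies $\bU\times\Sigma$ with $\Psi$ (see \cite{GG}). It is therefore enough to prove the same assertions for $\Psi$ and $\bR$.

By (H1), $\bR$ has a free open orbit on the flag variety of $\g$, and hence has finitely many orbits there. So $\CO\cap\Psi$ is a finite union of sets $\bR\cdot(\CO\cap\fb\cap\Psi)$, with $\fb$ a Borel subalgebra. The set $\CO\cap\fb$ is isotropic \cite[Theorem 3.3.7]{CG}. Since $\CO\cap\Psi$ is a fibre of the moment map of $\bR$, the $\bR$-orbits in it are orthogonal to all its tangent vectors. This proves the first assertion.

For the second we use the Weyl group, as in \cite{Kn2}. Let $\widetilde\Psi$ be the variety of pairs $(x,\fb)$ with $x\in\Psi\cap\fb$ and with the image $\lambda$ of $x$ in $\fb/\fn$ generic. Here $\fn$ is the nilradical of $\fb$. The set $(\lambda+\fn)\cap\Psi$ is nonempty exactly when $\lambda-\sff$ annihilates $\fr\cap\fb$. For generic $\lambda$ this means that
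\begin{equation}\label{full}
 \fr\cap\fb\subset\fn\cap\sff^\perp.
\end{equation}
In that case the set is an affine space under the conormal space of the orbit $\bR\cdot\fb$. So the irreducible components of $\widetilde\Psi$ correspond to the orbits satisfying \eqref{full}. The Weyl group permutes these components transitively, since $\Psi$ is irreducible. We claim that each simple reflection $s_\alpha$ preserves the component of the open orbit.

The reflection $s_\alpha$ does not change the minimal parabolic subalgebra $\mathfrak q\supset\fb$ of type $\alpha$. For generic $\mathfrak q$, the algebra $\mathfrak j=\fr\cap\mathfrak q$ is one dimensional. It lies in every Borel subalgebra of $\mathfrak q$ outside the open orbit. We may take $\mathfrak q\supset\fb_L+\theta\fu$, where $\fb_L$ is a generic Borel subalgebra of $\fl$.

If $\alpha$ is a root of $\fl$, then $\mathfrak j$ is toral by (H1). Otherwise $\mathfrak j$ is the $\fb_L$-stable line in an irreducible $\fl$-summand of the $2$-eigenspace of $\sh$. These lines span the summand as $\fb_L$ varies. Also $\sff$ pairs nontrivially with the summand, because $[\fl,\sff]$ is the whole $(-2)$-eigenspace. Thus $\la\sff,\mathfrak j\ra\ne0$. In both cases the other orbits violate \eqref{full}, which proves the claim.

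Hence only the open orbit contributes, and $\CO\cap\Psi$ is isomorphic to it for generic $\CO$.
\end{proof}

\section{The rate of decay of Whittaker functions}\label{s4}

Let $V,V_0,\ell$ be as in Theorem \ref{an}, and assume that $\se\neq0$. Rescale the form so that $|\sh|=2$. Put $a_b=\exp(b\sh/2)$ for $b\in\R$, and always write $y=e^b$. After replacing $\ell$ by a suitable $\ell\circ a_b$, the functions $W_v(g)=\ell(gv)$ satisfy
\begin{equation}\label{equiv}
 W_{Xv}(l)=\tfrac i2\la\Ad(l)^{-1}\sff,X\ra\,W_v(l),\qquad X\in\fu,\ l\in L.
\end{equation}

Let $\mathfrak z$ be the orthogonal complement of $\sh$ in $\p_{L,\R}$. Then $L/K_L=\R\times Y$ isometrically, where the first coordinate is $b$ and $Y=\exp(\mathfrak z)\cdot o$. Let $d$ be the distance from the base point $o$ in $Y$. Put
\[
 Q(l)=\tfrac12|\Ad(l)^{-1}\sff|^2=e^{2b}q(z),\qquad l=(b,z).
\]
The function $q$ is convex along geodesics through $o$, and $q(o)=1$. It is critical at $o$, because $[\se,\sff]=\sh$ is orthogonal to $\mathfrak z$. Hence $q\ge1$, and $q$ is nondecreasing along rays from $o$.

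Define $F(l)\in V_0^*$ by $F(l)(v)=W_v(l)$. This is a section of a homogeneous Hermitian bundle on $\R\times Y$. Let $\Delta$ be the connection Laplacian of this bundle.

Take an orthonormal basis $\{X_j\}$ of $\fu_\R$ consisting of eigenvectors of $\sh$. Put $\kappa_j=(X_j+\theta X_j)/\sqrt2\in\fk$. The vectors $\sqrt2X_j-\kappa_j$ form an orthonormal basis of $\p_\R\cap\p_L^\perp$, and
\[
 (\sqrt2X_j-\kappa_j)^2=2X_j^2-2\sqrt2X_j\kappa_j+[X_j,\theta X_j]+\kappa_j^2,\qquad [X_j,\theta X_j]\in\p_L.
\]
The Casimir element acts by a scalar, so \eqref{equiv} gives
\begin{equation}\label{pde}
 (-\Delta+Q)F=A_1\nabla F+A_0F.
\end{equation}
Here $A_1$ is constant in left invariant frames, and $A_0$ is an affine function of $\Ad(l)^{-1}\sff$. In particular $A_0=O(1+\sqrt Q)$.

Let $z$ range over a compact set and let $y\geq1$. After magnification by $y$, equation \eqref{pde} has bounded coefficients. Combining interior elliptic estimates with \eqref{equiv} and the decomposition $\g=\fu+\p_L+\fk$, we get
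\begin{equation}\label{ell}
 |W_v(l)|\le C_v\,y^k\sup_{\operatorname{dist}(l',l)\le1/y}|F(l')|,\qquad v\in V_k.
\end{equation}

Define the rate of decay at $z\in Y$ by
\[
 \phi(z)=\sup_{\Omega\ni z}\ \liminf_{b\to\infty}\Bigl(-y^{-1}\log\sup_{z'\in\Omega}|F(b,z')|\Bigr),
\]
where $\Omega$ runs over the neighborhoods of $z$. This function is lower semicontinuous. It is nonnegative, since $\ell$ is continuous and $V$ has moderate growth.

\begin{lem}\label{finite}
We have $\phi(o)<\infty$.
\end{lem}
\begin{proof}
By Lemma \ref{fin}, there are finitely many $v_j\in V_{k_j}$ whose symbols span the $K_H$-invariants of $\gr V|_{\p_L\cap\h^\perp}$. Each $v\in V_k$ is then a combination of the $v_j$ with $k_j=k$, modulo $V_{k-1}+(\h+\fu)V_{k-1}$ and vectors with zero $K_H$-average. Since $a_b$ commutes with $H$, induction on $k$ gives
\[
 W_v(a_b)=\sum_j P_j(y)W_{v_j}(a_b),
\]
with polynomials $P_j$ of degree at most $k-k_j$. So the vector $\Phi=(y^{-k_j}W_{v_j}(a_b))_j$ never vanishes. Taking $v=\sh v_j$ shows that $|d\Phi/dy|\le C|\Phi|$ for $y\ge1$. Hence $|\Phi|\ge ce^{-Cy}$ for some $c>0$, and \eqref{ell} finishes the proof.
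\end{proof}

We recall the local Carleman estimate \cite[Section 7.2]{Zw}. Call a smooth real function $w$ on $\R\times Y$ \emph{pseudoconvex} at a point if, at that point,
\[
 \beta(\xi):=\Hess w(\xi,\xi)+\Hess w(\nabla w,\nabla w)-\tfrac12\nabla w\cdot\nabla Q>0
\]
for all tangent vectors $\xi\perp\nabla w$ with $|\xi|^2+Q=|\nabla w|^2$. In that case, for small $\hbar>0$ and all smooth $u$ supported near the point,
\begin{equation}\label{carl}
 \hbar^{1/2}\bigl(\|e^{w/\hbar}u\|+\|e^{w/\hbar}\hbar\nabla u\|\bigr)\le C\|e^{w/\hbar}(-\hbar^2\Delta+Q)u\|.
\end{equation}
The norms are $L^2$-norms. Error terms of size $\hbar(|u|+|\hbar\nabla u|)$ are absorbed by the left side, so the estimate also holds for sections of our bundle.

\begin{prp}\label{rate}
We have $\phi(o)=1$, and $\phi\ge1$ on $Y$.
\end{prp}
\begin{proof}
Put $\varrho=\sqrt{1+d^2}$. Its gradient and Hessian are bounded. Let $\delta>0$ be small. By Lemma \ref{finite}, $\phi+\delta\varrho$ attains a finite minimum at some point $z_0$. Put
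\[
 \varphi=\phi(z_0)+\delta\varrho(z_0)-\delta\varrho,\qquad w=e^b\varphi.
\]
Then $\varphi\le\phi$, with equality at $z_0$.

We claim that $w$ is not pseudoconvex at $(0,z_0)$. Suppose that it is. Then so is $w'=w-\eta\operatorname{dist}(\cdot,(0,z_0))^2$ for small $\eta>0$. Put $F_\hbar(b,z)=F(b-\log\hbar,z)$. By \eqref{pde}, locally
\[
 |(-\hbar^2\Delta+Q)F_\hbar|\le C\hbar(|F_\hbar|+|\hbar\nabla F_\hbar|).
\]
On a small compact shell around $(0,z_0)$ we have $w'<e^b\phi$. So $e^{w'/\hbar}F_\hbar$ and $e^{w'/\hbar}\nabla F_\hbar$ are $O(e^{-c/\hbar})$ there, for some $c>0$. Apply \eqref{carl}, with weight $w'$, to $F_\hbar$ times a cutoff function whose derivatives are supported in the shell. Together with \eqref{ell}, this shows that $e^{w'/\hbar}F_\hbar$ is exponentially small near $(0,z_0)$ as $\hbar\to0$. Thus $\phi(z_0)>\varphi(z_0)$, a contradiction. The claim follows.

So there is a vector $\xi$ at $(0,z_0)$ with $|\xi|^2+q=\varphi^2+|\nabla\varphi|^2$ and $\beta(\xi)\le0$. Since $q\ge1$ and $\varphi(z_0)\geq0$, we have $\varphi(z_0)\ge\frac12$. A direct calculation, using the equation for $|\xi|^2$, gives
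\[
 \beta(\xi)=\varphi\,(|\xi|^2+|\nabla\varphi|^2)+\Hess w(\xi,\xi)+\Hess\varphi(\nabla\varphi,\nabla\varphi)+\tfrac\delta2\nabla\varrho\cdot\nabla q.
\]
The last term is nonnegative. The sum of the two middle terms is at least $-C\delta(|\xi|^2+|\nabla\varphi|^2)$, where $C$ depends only on $Y$. For small $\delta$ it follows that $\xi=0$ and $\nabla\varphi=0$. Hence $z_0=o$ and $\phi(o)^2=q(o)=1$. Finally $\phi\ge1+\delta-\delta\varrho$ for all small $\delta$, so $\phi\geq1$.
\end{proof}

\section{Passage to the limit and proof of Theorem \ref{an}}\label{s5}

Suppose first that $\se=0$, so that $\Sigma_\p=\p\cap\h^\perp$. Let $k$ be minimal with $\ell|_{V_k}\neq0$. Then $\ell$ induces a nonzero functional on $\gr_kV$. It is $K_H$-invariant and $\tau$-anti-invariant, and it kills $\p_H\gr_{k-1}V$. This proves the theorem in this case. From now on $\se\ne0$, and we keep the notation of Section \ref{s4}.

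\begin{prp}\label{limit}
There is a nonzero $K_H$-invariant and $\tau$-anti-invariant functional on $\gr V|_\CA$ which is killed by a power of the maximal ideal of $x_0$.
\end{prp}
\begin{proof}
Let $\mathcal S$ be the set of closed $\bK_H$-orbits in $(\CA\cap\CN)-x_0\subset\p_L$. It is finite by Lemma \ref{fin}. Fix $\delta>0$. It will be taken small in terms of $\mathcal S$.

\smallskip
\emph{Step 1: extremal points.} Put
\[
 M(y)=\max_{d(z)\le1}e^{y-\delta y\,d(z)}|F(b,z)|.
\]
Proposition \ref{rate} gives $\limsup y^{-1}\log M(y)=0$. Given a small $\varepsilon>0$, choose a large $y'$ such that $\log M(y')\ge-\varepsilon^2y'$ and $\log M(y)\le\varepsilon^2y$ for $y\ge y'/2$. Maximize $\log M(y)-\varepsilon|y-y'|$ over $y\ge y'/2$. The maximum is attained at a point $(1+O(\varepsilon))y'$. Letting $\varepsilon\to0$, we obtain $y_n=e^{b_n}\to\infty$ and $\varepsilon_n\to0$ such that
\[
 \log M(y_n)=o(y_n),\qquad M(y)\le e^{\varepsilon_n|y-y_n|}M(y_n)\quad\text{for }|y-y_n|\le y_n/4.
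\]
Let $z_n=\exp(p_n/y_n)\cdot o$, with $p_n\in\mathfrak z$, be a point at which $M(y_n)$ is attained. Since $\phi+\delta d>1$ away from $o$, we have $z_n\to o$. After passing to a subsequence, one of the following holds.
\begin{itemize}
\item[(a)] The $p_n$ are bounded. Put $g_n=a_{b_n}$ and $c_n=e^{y_n}/M(y_n)$.
\item[(b)] $|p_n|\to\infty$ and $p_n/|p_n|\to p_0$. Put $g_n=a_{b_n}\exp(p_n/y_n)$ and $c_n=|F(g_n)|^{-1}$.
\end{itemize}

\smallskip
\emph{Step 2: the limit.} The functions
\[
 (t,p)\longmapsto c_nF\bigl(g_n\exp(y_n^{-1}(t\sh/2+p))\bigr),\qquad (t,p)\in\R\times\mathfrak z,
\]
are locally uniformly bounded. By \eqref{pde}, a subsequence converges with all derivatives to a solution $F_\infty$ of the Euclidean equation $\Delta F_\infty=F_\infty$. This solution is real analytic. It is nonzero by the choice of $z_n$, and it satisfies
\begin{equation}\label{bound}
 |F_\infty|\le e^{-t+\delta|p|}\ \text{ in case (a)},\qquad |F_\infty|\le e^{-t+\delta\la p_0,p\ra}\ \text{ in case (b)}.
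\end{equation}
By \eqref{ell}, we may also assume that the limits
\[
 \lambda(\bar v)=\lim_n c_ny_n^{-k}W_v(g_n),\qquad v\in V_k,
\]
exist. They define a functional $\lambda$ on $\gr V$. The Taylor coefficients of $F_\infty$ at $0$ are the values of $\lambda$ on $S(\p_L)V_0$, so $\lambda\ne0$.

Let $X\in\fu$. By \eqref{equiv}, the symbol of $X-\theta X$ acts on $\lambda$ by the scalar $i\la\sff,X\ra=\la x_0,X-\theta X\ra$. For $X\in\p_H$, the functional $\ell\circ g_n$ kills $\Ad(g_n)^{-1}X$, and this element tends to $X$. Hence $\lambda$ factors through $\gr V|_\CA$. Multiplying $\lambda$ by a polynomial $P(x-x_0)$ on $x_0+\p_L$ corresponds to applying the constant coefficient operator $P(\partial)$ to $e^tF_\infty$.

\smallskip
\emph{Step 3: case (b) does not occur.} For $X\in\fk_H$ we have
\[
 \Ad(g_n)^{-1}X=\kappa'_n+y_n^{-1}|p_n|\,\xi_n,
\]
where $\kappa'_n\in\fk$ is bounded, $\xi_n\in\p$, and $\xi_n\to[X,p_0]$. Dividing the invariance equation by $|p_n|$ shows that $\lambda$ is killed by $[X,p_0]$.

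The function $e^{t-\delta\la p_0,p\ra}F_\infty$ is bounded and nonzero. Let $\zeta\in\p_{L,\R}$ be a point in the support of its Fourier transform, and put $u=\delta p_0+i\zeta$. Every polynomial on $x_0+\p_L$ which kills $\lambda$ vanishes at $x_0+u$. Hence
\[
 x_0+u\in\CA\cap\CN,\qquad \la\zeta,[\fk_H,p_0]\ra=0.
\]
By the second condition, $u$ is a critical point of the Hermitian norm on its $\bK_H$-orbit. So this orbit is closed \cite{KN}, and it belongs to $\mathcal S$. The real part of the equation $\la x_0+u,x_0+u\ra=0$ gives $|\zeta|=\delta$. Thus $u$ has norm $\sqrt2\,\delta$. This is impossible once $\sqrt2\,\delta$ is less than the distance from $0$ to every nonzero orbit in $\mathcal S$.

\smallskip
\emph{Step 4: case (a).} Now $g_n$ commutes with $K_H$ and is fixed by $\tau$. So $\lambda$ is $K_H$-invariant and $\tau$-anti-invariant.

Consider the solutions $f$ of $\Delta f=2\partial_tf$ with finite norm $\|f\|=\sup e^{-\delta|p|}|f|$. By \eqref{bound}, $e^tF_\infty$ is one of them. Each such $f$ equals its convolution with the heat kernel of $\Delta-2\partial_t$ at any time $s>0$. Differentiating the kernel gives
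\[
 \|\nabla f\|\le Cs^{-1/2}e^{Cs\delta^2}\|f\|.
\]
Take $s=\delta^{-2}$. It follows that a polynomial $P$ without constant term acts on these solutions with norm at most $C_P\delta$, where $C_P$ is independent of $\delta\le1$.

Let $P$ run through a fixed finite set of homogeneous generators of $\C[\p_L]^{K_H}$ of positive degree. By Lemma \ref{fin}, $\lambda$ generates a finite dimensional module over this algebra. The eigenvalues of $P$ on this module are values of $P$ on $\mathcal S$, and they have absolute value at most $C_P\delta$. For small $\delta$ they are therefore zero.

Thus $\lambda$ is killed by a power of the augmentation ideal of $\C[\p_L]^{K_H}$. Modules of covariants are finitely generated over the invariants, and $\lambda$ is $K_H$-invariant. Hence $\lambda$ is also killed by a power of the maximal ideal of $x_0$.
\end{proof}

It remains to pass from $\CA$ to $\Sigma_\p$. Put $S_\p=x_0+\p^{y_0}$. The map $(\kappa,s)\mapsto\Ad(e^\kappa)s$ from $[\p,y_0]\times S_\p$ to $\p$ is a local isomorphism at $(0,x_0)$. By Lemma \ref{compl}, the preimage of $x_0+\p_L$ is the graph of a map $s\mapsto\kappa(s)$. We obtain an isomorphism
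\[
 \alpha(s)=\Ad(e^{\kappa(s)})s
\]
from the formal neighborhood of $x_0$ in $S_\p$ to that in $x_0+\p_L$. It commutes with $K_H$ and $\tau$. As $\gr V$ is $\bK$-equivariant, $\alpha$ identifies the restrictions of $\gr V$ to the two formal neighborhoods.

So the functional of Proposition \ref{limit} becomes a functional $\lambda'$ on $\gr V|_{S_\p}$. It is killed by a power of the maximal ideal of $x_0$, and by the functions $\la X,\alpha(s)\ra$ for $X\in\p_H$. Since $X$ commutes with $x_0$,
\begin{equation}\label{lead}
 \la X,\alpha(s)\ra=\la X,s\ra+(\text{terms of order at least two at }x_0).
\end{equation}

The action $t\cdot x=t^2\Ad(t^{-h_0})x$ of $\C^\times$ fixes $x_0$, and its weights on $\p^{y_0}$ are at least $2$. It makes $\gr V|_{S_\p}$ a graded module, with degrees bounded below. The grading is preserved by $K_H$ and $\tau$. In \eqref{lead}, the first term has degree $2$ and the others have degree at least $4$. The functional $\lambda'$ vanishes in large degrees. Its nonzero homogeneous component of highest degree is therefore killed by the functions $\la X,s\ra$, $X\in\p_H$. This component is a nonzero $K_H$-invariant and $\tau$-anti-invariant functional on $\gr V|_{\Sigma_\p}$. Theorem \ref{an} is proved.

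\section{A filtration of the Hecke algebra}\label{s6}

By \cite{Ad}, $\bG$ has an involution $C$ defined over $\R$ with two properties. It inverts a maximal torus $\mathbf T$, and it carries every irreducible representation of $G$ to its contragredient. After conjugating $C$, we may assume that it commutes with $\theta$. Put $\sigma(g)=C(g)^{-1}$, and let $\bG\times\bG$ act on $\bG$ by
\[
 (g_1,g_2)\cdot g=g_1g\,\sigma(g_2).
\]
The moment map identifies $T^*\bG$ with the set of triples $(g,x,x')$ such that $x=\Ad(g)\sigma(x')$. The lift of $\sigma$ to $T^*\bG$ is
\[
 \tau(g,x,x')=(\sigma(g),x',x).
\]

Let $R$ be the algebra of $K$-finite distributions on $G$ supported in $K$ (see \cite[Chapter I]{KV}). It is the space of sections of the algebraic $D$-module on $\bG$ generated by the Haar measure $\delta_K$. It is a $(\g\times\g,K\times K)$-module, on which $\sigma$ induces an involution $\tau$.

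Let $V$ be irreducible. It carries a nondegenerate bilinear form $B$ with $B(gu,v)=B(u,\sigma(g)v)$. By Schur's lemma, $B(v,u)=\epsilon B(u,v)$ for a sign $\epsilon$. Identify $u\otimes v$ with the operator $B(v,\cdot)u$. The action of $R$ on $V$ then gives a nonzero homomorphism
\begin{equation}\label{hecke}
 R\longrightarrow V\widehat\otimes V
\end{equation}
of $(\g\times\g,K\times K)$-modules. It carries $\tau$ to the map $u\otimes v\mapsto\epsilon\,v\otimes u$.

The order filtration of $R$ has infinite dimensional steps, so it does not induce a filtration of the kind used in Theorem \ref{an}. We cut it down by bounding poles at infinity.

Choose a smooth projective toroidal compactification $\overline\bG$ of $\bG$ with $\theta$-stable fan \cite[Section 6.2]{BrK}. Both $\theta$ and $\sigma$ extend to it. The boundary is a divisor with simple normal crossings, and $\sigma$ preserves each of its components $D_i$. The logarithmic tangent bundle is generated by $\g\times\g$ (see \cite{BB}), so
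\[
 T^*_{\log}\overline\bG\subset\overline\bG\times\g\times\g.
\]
After a barycentric subdivision, every $D_i$ which contains a $\theta$-fixed point is $\theta$-stable. The closure $\overline\bK$ of $\bK$ is a union of components of the fixed locus of $\theta$. It is smooth and transversal to all boundary strata, and $\theta$ acts trivially on the lines $\CO(D_i)$ over it.

Let $\CY\subset\overline\bK\times\p\times\p$ be the conormal bundle of $\overline\bK$. Put
\[
 \CX=\overline\bK\times\Sigma_\p\times\Sigma_\p,\qquad Z=\CY\cap\CX,\qquad \Gamma=\bK_H\times\bK_H,\qquad \widetilde\Gamma=\bH\times\bH.
\]
The intersection is scheme theoretic. Thus $Z$ is the zero scheme of a $\Gamma$-invariant section of the bundle $\CE=(\p\times\p)/\CY$ on $\CX$, which has rank $\dim\p$.

There are ample $\theta$-invariant divisors $D=\sum d_iD_i$ with all $d_i>0$. We choose one generically, in the following sense. For $m\in\CX$, the connected stabilizer $\widetilde\Gamma_m^\circ$ acts on the lines $\CO(D_i)_m$ through a subtorus of $\prod_i\C^\times$. Only the coordinates of $\theta$-stable divisors are involved, and only finitely many subtori occur. We require that the character $(d_i)$ be nontrivial on each of these subtori which is nontrivial. From now on, semistability refers to $D$.

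\begin{lem}\label{stab}
Let $m\in\CX$ have a $\Gamma$-orbit which is closed in $\CX^\sst$. Then $\widetilde\Gamma_m^\circ$ is reductive and acts trivially on every line $\CO(D_i)_m$.
\end{lem}
\begin{proof}
Apply Luna's criterion to the affine cone over $\overline\bG\times\Sigma\times\Sigma$, with the involution $(\theta,-\theta,-\theta)$. It shows that $m$ is $\widetilde\Gamma$-semistable and has a closed orbit in the semistable locus. So $\widetilde\Gamma_m^\circ$ is reductive and acts trivially on $\CO(D)_m$. Now use the choice of $D$.
\end{proof}

Let $\mathcal R_{n,k}$ be the sheaf on $\overline\bG$ obtained by applying at most $k$ logarithmic vector fields to $\CO_{\overline\bK}(nD)\,\delta_K$. Let $R_{n,k}\subset R$ be its space of sections, and put $R_n=\bigcup_kR_{n,k}$. The $R_n$ are $\tau$-stable submodules of $R$, and $\bigcup_nR_{n,0}=\C[\bK]\delta_K$.

\begin{lem}\label{serre}
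For large $n$, the space $R_{n,0}$ is finite dimensional, $R_{n,k}=U_k(\g\times\g)R_{n,0}$, and
\[
 \gr R_n|_{\Sigma_\p\times\Sigma_\p}=H^0(Z,\CO(nD)).
\]
This identification is compatible with $\Gamma$ and $\tau$.
\end{lem}
\begin{proof}
Take local coordinates $(t,u,w)$ in which the boundary is $\prod t_i=0$ and $\overline\bK$ is $w=0$. The logarithmic fields $t_i\partial_{t_i}$ and $\partial_{u_j}$ preserve $\CO_{\overline\bK}(nD)\delta_K$. Hence
\[
 \mathcal R_{n,k}=\bigoplus_{|\alpha|\le k}\partial_w^\alpha\,\CO_{\overline\bK}(nD)\delta_K.
\]
So the associated graded sheaf is the direct image of $\CO_\CY(nD)$. The variety $\CY$ is projective over $\p\times\p$, and $D$ is relatively ample. For large $n$, Serre's vanishing theorem gives $\gr R_n=H^0(\CY,\CO(nD))$. It also shows that this module is generated in degree zero, and that its formation commutes with restriction to $\Sigma_\p\times\Sigma_\p$.
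\end{proof}

For large $n$, the image of $R_{n,0}$ under \eqref{hecke} is nonzero, and is therefore a generating subspace. With this choice $\gr(V\widehat\otimes V)$ is a quotient of $\gr R_n$. Thus Theorem \ref{alg} follows from the next proposition.

\begin{prp}\label{main}
For large $n$, the involution $\tau$ is the identity on $H^0(Z,\CO(nD))^\Gamma$.
\end{prp}

\section{Depth of the invariants and proof of Theorem \ref{alg}}\label{s7}

Let $\CM\subset T^*_{\log}\overline\bG$ be the preimage of $S\times S$, where $S=x_0+\g^{y_0}$. The slice $S$ is a Poisson transversal \cite{GG}. So $\CM$ is smooth and transversal to the boundary strata, and it carries a nondegenerate logarithmic symplectic form. The group $\widetilde\Gamma$ acts on $\CM$. The zero fibre $\widetilde Z$ of its moment map is the preimage of $\Sigma\times\Sigma$.

The involution $\vartheta(g,x,x')=(\theta g,-\theta x,-\theta x')$ of $\CM$ is anti-symplectic and commutes with $\tau$. The scheme $Z$ is the part of the fixed scheme $\widetilde Z^\vartheta$ which lies over $\overline\bK$. A superscript ``in'' will denote the part of a variety lying over $\bG$.

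\begin{lem}\label{interior}
We have $\dim Z^\inn\git\Gamma\le r$. A general point of any $r$-dimensional component corresponds to a free closed $\Gamma$-orbit which is $\tau$-stable and consists of smooth points of $Z$.
\end{lem}
\begin{proof}
Stratify $\widetilde Z^\inn\git\widetilde\Gamma$ by the conjugacy class of the stabilizer of the closed orbit. Each stratum is smooth and inherits a symplectic form from $\CM$ (see \cite{SL,Lo}). Let $\Xi$ be a component of a stratum, of dimension $2e$. Consider the map $\Xi\to\g\git\bG$ induced by $x$.

Its fibres are isotropic. Indeed, the preimage in $T^*\bG$ of a product of two adjoint orbits is empty or a single $\bG\times\bG$-orbit. On that preimage the symplectic form is pulled back from the two adjoint orbits, so Lemma \ref{orb} applies. It follows that $e\le r$, and that the map is dominant if $e=r$.

Suppose that $e=r$. Then $\Xi$ has a dense set of points $(g,x,x')$ with $x$ generic. By Lemma \ref{orb}, such a point has trivial stabilizer. Also $x'$ is conjugate to $x$ under $\bG$, so by the same lemma we may move the point by $\widetilde\Gamma$ until $x'=x$. Write $x=\Ad(k)x_1$ with $k\in\bG$ and $x_1$ regular in $\Lie\mathbf T$. The equation $x=\Ad(g)\sigma(x)$ gives $g=kt\sigma(k)$ for some $t\in\mathbf T$. Hence $\sigma(g)=g$. Thus $\Xi$ consists of free orbits, and $\tau$ is the identity on $\Xi$.

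By Luna's criterion, $Z^\inn\git\Gamma\to\widetilde Z^\inn\git\widetilde\Gamma$ is finite and preserves closed orbits. Its image is fixed pointwise by the anti-symplectic involution $\vartheta$. So the image meets $\Xi$ in dimension at most $e$. This proves the bound on the dimension.

It also shows that a general point of an $r$-dimensional component is represented by a point $m\in Z^\inn$ which has trivial stabilizer in $\widetilde\Gamma$ and satisfies $\tau m=\gamma m$ for some $\gamma\in\widetilde\Gamma$. Applying $\vartheta$ gives $\theta\gamma=\gamma$, so $\gamma\in\Gamma$. The moment map is a submersion at $m$. Hence $\widetilde Z$ and its fixed scheme $Z$ are smooth at $m$.
\end{proof}

\begin{lem}\label{dense}
The open subset $Z^\inn\git\Gamma$ is dense in $Z^\sst\git\Gamma$.
\end{lem}
\begin{proof}
Let $m$ be a point whose orbit is closed in $Z^\sst$. We show that $m$ is a limit of points of $Z^\inn$. Put $\bS=\widetilde\Gamma_m^\circ$. By Lemma \ref{stab}, $\bS$ is reductive and acts trivially on the normal lines of the boundary divisors through $m$. So near $m$ the fixed locus $\CM^\bS$ is smooth and transversal to the boundary strata. Its logarithmic tangent space at $m$ is the $\bS$-invariant part of that of $\CM$.

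The components of the moment map along $\fs=\Lie\bS$ are locally constant on $\CM^\bS$, so they vanish near $m$. Thus the moment map sends a neighborhood of $m$ in $\CM^\bS$ to $(\fs^\perp)^\bS$, where $\fs^\perp\subset(\Lie\widetilde\Gamma)^*$. The image of its logarithmic differential at $m$ on $\CM$ contains $\fs^\perp$, by nondegeneracy of the symplectic form. Taking $\bS$-invariants, we see that the map from $\CM^\bS$ to $(\fs^\perp)^\bS$ is a logarithmic submersion at $m$.

Hence $\widetilde Z^\bS$ is smooth at $m$, and the equations of the boundary divisors through $m$ form part of a coordinate system on it. The involution $\vartheta$ preserves $\widetilde Z^\bS$ and acts trivially on the normal lines of these divisors. So its fixed locus in $\widetilde Z^\bS$ is again transversal to the boundary at $m$. This fixed locus lies in $Z$ near $m$, and it meets $Z^\inn$ arbitrarily close to $m$.
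\end{proof}

We use Van den Bergh's theorem \cite{VdB} in the following special case of \cite[Theorem 4.4.3]{SVdB}. Let $N$ be a self-dual representation of a connected reductive group $\bS$, having a closed orbit with finite stabilizer. Let $E$ be an irreducible representation whose highest weight $\nu$ satisfies
\begin{equation}\label{window}
 \la\nu+2\rho_\bS,\gamma\ra<\tfrac12|N|_\gamma
\end{equation}
for all nontrivial cocharacters $\gamma$ of the maximal torus. Then $(E^*\otimes\C[N])^\bS$ is zero or a maximal Cohen-Macaulay $\C[N]^\bS$-module.

\begin{lem}\label{cm}
The quotient $\CX^\sst\git\Gamma$ has pure dimension $\dim\p+r$. For all $j$ and $n$, the sheaf
\[
 \mathcal C_j=\bigl(\textstyle\bigwedge^j\CE^*\otimes\CO(nD)\bigr)^\Gamma
\]
on it is maximal Cohen-Macaulay wherever it is nonzero.
\end{lem}
\begin{proof}
Let $m$ have a closed orbit in $\CX^\sst$. Put $\bS=\Gamma_m^\circ$, and let $N$ be the slice representation at $m$. By Lemma \ref{stab}, $\bS$ acts trivially on $\CO(nD)_m$, and the component of $\CX^\bS$ through $m$ contains a point $(k,x,x')$ with $k\in\bK$. The representations of $\bS$ on the fibres of an equivariant bundle are constant along this component.

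Write the embedding of $\bS$ in $\Gamma$ as $s\mapsto(s_1,s_2)$. Then $s_1=kC(s_2)k^{-1}$. Let a superscript $(i)$ indicate the action through $s_i$. Lemma \ref{compl} gives
\[
 T_m\CX\cong\fk^{(1)}\oplus(\p_L/\p_H)^{(1)}\oplus(\p_L/\p_H)^{(2)},\qquad \CE_m\cong\p^{(1)}.
\]
These representations are orthogonal. So is $\Lie\Gamma/\fs$, and therefore so is $N$.

Let $\gamma=(\gamma_1,\gamma_2)$ be a nontrivial cocharacter of $\bS$. The relation between $s_1$ and $s_2$ shows that $|\fk|_{\gamma_i}$ and $|\p|_{\gamma_i}$ do not depend on $i$. Both $\fk/\fk_L$ and $\p/\p_L$ are isomorphic to $\fu$ as $\bK_H$-modules. Hence
\[
 |\fk|_{\gamma_1}-|\p|_{\gamma_1}=\tfrac12\sum_{i=1,2}\bigl(|\fk_L|_{\gamma_i}-|\p_L|_{\gamma_i}\bigr).
\]
Since $T_m\CX\cong N\oplus\Lie\Gamma/\fs$, we obtain from (H2) that
\begin{equation}\label{key}
 |N|_\gamma-|\fs|_\gamma-|\CE_m|_\gamma=\sum_{i=1,2}\bigl(\tfrac12|\fl|_{\gamma_i}-|\h|_{\gamma_i}\bigr)>0.
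\end{equation}

Generic orbits in an orthogonal representation are closed \cite{Lu1}. By the slice theorem \cite{Lu2}, generic orbits in $\CX^\sst$ near $m$ are therefore closed, and their slice representations are trivial. Inequality \eqref{key}, applied at such an orbit, shows that its stabilizer is finite. So $N$ has a closed orbit with finite stabilizer, and the quotient has dimension $\dim\CX-\dim\Gamma$. This equals $\dim\p+r$, by Lemma \ref{compl} and \eqref{rank}.

Every weight $\nu$ of an exterior power of $\CE_m$ satisfies $\la\nu,\gamma\ra\le\frac12|\CE_m|_\gamma$. Also $\la2\rho_\bS,\gamma\ra\le\frac12|\fs|_\gamma$. So \eqref{key} implies \eqref{window}. By the slice theorem, $\mathcal C_j$ is \'etale locally the module $(\bigwedge^j\CE_m^*\otimes\CO(nD)_m\otimes\C[N])^{\Gamma_m}$. This is a direct summand of the module of $\bS$-invariants, to which Van den Bergh's theorem applies.
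\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
The sheaves $\mathcal C_j$, for $0\le j\le\dim\p$, form the invariant part of the Koszul complex of $Z$. The homology of this complex is supported in $Z^\sst\git\Gamma$. By Lemmas \ref{interior}, \ref{dense} and \ref{cm}, this support has codimension at least $\dim\p$.

We claim that the complex is exact in positive degrees. If it is not, localize at a generic point of the support of its higher homology. There the nonzero terms have depth at least $\dim\p$, by Lemma \ref{cm}, and the higher homology has finite length. The acyclicity lemma \cite[Lemme 1.8]{PS} then says that the higher homology is zero, a contradiction.

So the complex resolves $\mathcal H=\CO_{Z^\sst}(nD)^\Gamma$. At a point of codimension $c$ in $\CX^\sst\git\Gamma$, the sheaf $\mathcal H$ is therefore zero or has depth at least $c-\dim\p$. Consequently every associated point of $\mathcal H$ is the generic point of an $r$-dimensional component of $Z^\sst\git\Gamma$. By Lemma \ref{dense}, it lies in $Z^\inn\git\Gamma$, where $\CO(nD)$ is canonically trivial. By Lemma \ref{interior}, the quotient is reduced at such a point, and $\tau$ is the identity on the corresponding component. So every $\tau$-anti-invariant section of $\mathcal H$ is zero.

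Finally, $\bigoplus_nH^0(Z,\CO(nD))^\Gamma$ is a finitely generated module over the graded ring of invariant sections on $\CX$. The elements which vanish on $Z^\sst$ form a finitely generated submodule. It is killed by a power of the ideal of elements of positive degree, so it is zero in large degrees. Thus $H^0(Z,\CO(nD))^\Gamma$ embeds in the sections of $\mathcal H$ for large $n$. This proves the proposition, and with it Theorem \ref{alg}.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}

Suppose that $\ell_1,\ell_2\in\Hom_{HU}(V,\psi)$ are linearly independent. Take $\epsilon$, $\tau$ and the generating subspace from Theorem \ref{alg}. The group $\bG\times\bG$, with the triple $((\se,\se),(\sh,\sh),(\sff,\sff))$ and the subgroup $\bH\times\bH$, again satisfies (H1) and (H2). The interchange of the two factors, together with $\tau$, is a symmetry. The functional
\[
 \ell=\ell_1\otimes\ell_2-\epsilon\,\ell_2\otimes\ell_1
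\]
on $V\widehat\otimes V$ is continuous, equivariant and nonzero, and $\ell\circ\tau=-\ell$. By Theorem \ref{an}, $\tau$ has the eigenvalue $-1$ on the space displayed in Theorem \ref{alg}. This contradicts that theorem, and Theorem \ref{A} is proved.

\medskip
Now consider one of the models of Theorem \ref{B}. Let $\bZ$ be the intersection of $\bH$ with the center of $\bG$. It is trivial, or $\mathbb G_m$, or $\operatorname{Res}_{\C/\R}\mathbb G_m$. In each case $H^1(\R,\bZ)=1$. Put $\mathbf A=\bH/[\bH,\bH]$, embed $\bH$ diagonally in $\bG\times\mathbf A$, and set
\[
 \bG'=(\bG\times\mathbf A)/\bZ,\qquad \bH'=\bH/\bZ.
\]
Suppose that $\Hom_{HU}(V,\chi\psi)\ne0$. Then $V\boxtimes\chi^{-1}$ is trivial on $\bZ(\R)$. By the vanishing of $H^1$, it descends to an irreducible representation $V'$ of $G'$, and
\[
 \Hom_{HU}(V,\chi\psi)=\Hom_{H'U}(V',\psi).
\]
It remains to check (H1) and (H2) for $\bH'$. These conditions depend only on the action of $\bH'$ on the adjoint group of $\bL$, over $\C$.

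For the groups in \eqref{whit}, this is the diagonal embedding $\PGL_2\subset\PGL_2^3$. The group $\PGL_2$ acts simply transitively on triples of distinct points of $\mathbb P^1$, and the stabilizer of two distinct points is a torus. This is (H1). Condition (H2) holds because $|\fl|_\gamma=3|\h|_\gamma$.

For the pairs in \eqref{red}, condition (H1) is the computation of the open Borel orbit and of the root types in \cite{WZ1}. For the first two pairs, a cocharacter $\gamma=(a_1,a_2;b_1,b_2)$ of $\GL_2\times\GL_2$ gives
\[
 |\fl|_\gamma-2|\h|_\gamma=2\sum_{i,j}|a_i-b_j|-2|b_1-b_2|\ \ge\ \sum_{i,j}|a_i-b_j|.
\]
This is positive unless $\gamma$ lies in $\bZ$. For the third pair, a nonzero cocharacter $\gamma=(a_1,a_2;b)$ of $\mathrm{Sp}_4\times\mathrm{Sp}_2$ gives
\[
 |\fl|_\gamma-2|\h|_\gamma=4\max(|a_1|,|b|)+4\max(|a_2|,|b|)-4|b|>0.
\]
So (H2) holds in all cases, and Theorem \ref{B} follows from Theorem \ref{A}.

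\end{document}
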